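\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Pk}{\mathcal{P}_k}
\newcommand{\blam}{\bm{\lambda}}

\title{The Warnaar--Zudilin identities derived from\\ corner moves of Toda type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The conjecture of Warnaar and Zudilin which unites the Andrews--Gordon identities with
  Macdonald's identities for powers of the eta function is proved in every rank and at every level.
  The multiple series is read as a partition function for zigzags of partitions,
  weighted by triangular matrices of Toda type,
  and local moves at the corners of the zigzag turn it into a constant term.
  The two conjectured identities are supplemented by a family which
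  contains all the Andrews--Gordon identities, and by companions for the other parities of the rank and the modulus.
\end{abstract}

\section{Introduction}

Let $\Pk$ be the set of partitions $\lambda=(\lambda_1,\dots,\lambda_k)$ with at most $k$ parts, where $k\ge1$,
and put $\lambda_{k+1}=0$.
Throughout the paper $0<q<1$, $(a)_m=\prod_{i=0}^{m-1}(1-aq^i)$, and
\begin{align*}
  |\lambda|=\sum_{j=1}^k\lambda_j,\qquad
  (\lambda,\mu)=\sum_{j=1}^k\lambda_j\mu_j,\qquad
  b_\lambda=\prod_{j=1}^k(q)_{\lambda_j-\lambda_{j+1}}.
\end{align*}
The {\em Andrews--Gordon identities} \cite{Andrews} state that for $0\le d\le k$
\begin{align}\label{eq:AG}
  \sum_{\lambda\in\Pk}\frac{q^{(\lambda,\lambda)+\lambda_{d+1}+\dots+\lambda_k}}{b_\lambda}
  =\frac{1}{(q)_\infty}\sum_{m\in\mathbb{Z}}(-1)^m q^{((2k+3)m^2+(2k+1-2d)m)/2}.
\end{align}
The right-hand side factors by Jacobi's triple product, and $k=1$ gives the Rogers--Ramanujan identities.

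The series on the left is attached to the root system $A_1$.
For $A_r$ one sums over $\blam=(\lambda^1,\dots,\lambda^r)\in\Pk^r$, with the quadratic form of the Cartan matrix
\begin{align*}
  E(\blam)=\sum_{i=1}^r(\lambda^i,\lambda^i)-\sum_{i=1}^{r-1}(\lambda^i,\lambda^{i+1}).
\end{align*}
Warnaar and Zudilin \cite[Conjecture 1.1]{WZ} conjectured that for $r=2n-1$ and $\tau\in\{0,1\}$
\begin{align}\label{eq:WZ}
  \sum_{\blam\in\Pk^r}\frac{q^{E(\blam)+\tau\sum_i(-1)^{i-1}|\lambda^i|}}{b_{\lambda^1}\cdots b_{\lambda^r}}
  =\frac{1}{(q)_\infty^{2n^2-n}}\sum_{m\in\mathbb{Z}^n}(-1)^{m_1+\dots+m_n}
  q^{\frac{\|v\|^2-\|u\|^2}{2h}}\prod_{i<j}\frac{v_j^2-v_i^2}{\rho_j^2-\rho_i^2},
\end{align}
where $h=2n+2k+1$, $\rho_i=i-\frac12$, $u_i=\rho_i+\tau k$ and $v=u+hm$.
(Their $k$ is our $k+1$.)
The case $n=1$ is \eqref{eq:AG} with $d=k$ or $d=0$.
The degenerate case $k=0$ is Macdonald's $A_{2n}^{(2)}$ identity for a power of the eta function \cite{Macdonald72}.

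Warnaar and Zudilin proved \eqref{eq:WZ} for $k=1$.
For even $r$ the analogue with $\tau=0$ is a theorem of Feigin and Stoyanovsky \cite{FS,Stoyanovsky},
obtained by representation theory.
Bartlett and Warnaar \cite{BW} expanded affine characters of this kind as sums of Hall--Littlewood polynomials,
see also \cite{GOW,RW}; the agreement of those sums with the series in \eqref{eq:WZ} was left as a conjecture.
Closely related conjectural identities arise in three-dimensional gauge theory \cite{CGK}.
We know of no earlier proof of \eqref{eq:WZ} for general $n$ and $k$.

In this paper \eqref{eq:WZ} is proved for all $n$, $k$ and $\tau$ (Theorem \ref{thm:main} in Section \ref{sec:identities}).
The same theorem extends the case $\tau=1$ to a family of $k+1$ identities which reduces to the whole of \eqref{eq:AG} when $n=1$.
It also covers both values of $\tau$ for even $r$, and for $\tau=0$ it gives analogues of
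Bressoud's identities for even moduli \cite{Bressoud}.
All these come from one constant term formula with two free parameters (Theorem \ref{thm:constantTerm} in Section \ref{sec:zigzags}).

The scheme of the proof resembles that of Kamioka's work on reverse plane partitions \cite{Kamioka}.
There a lattice is weighted by a solution to the discrete Toda molecule.
A local identity, applied along one diagonal, deletes a corner without changing the partition function,
and the partition function is read off from the simplest lattice so obtained.
Here the triangular matrices behind the Toda molecule are indexed by partitions (Section \ref{sec:polynomials}),
and the lattice is a zigzag with two kinds of corners (Section \ref{sec:zigzags}).
Deleting the valleys produces the series in \eqref{eq:WZ}, whereas summing over the peaks produces a constant term.
Note that Garrett, Ismail and Stanton \cite{GIS} prove the Rogers--Ramanujan identities by
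integrating a theta function against the $q$-Hermite weight, which is the case $k=r=1$ of our constant term.
Cherednik and Feigin \cite{CF} obtain other multiple series from products of theta functions by using nil-DAHA.

\section{Orthogonal polynomials and the discrete Toda molecule}
\label{sec:polynomials}

We first recall the published results on which the paper relies.
A sign $\pm$ in an exponent stands for the product over both signs, as in $(ay^\pm)_\infty=(ay)_\infty(a/y)_\infty$.
For $y=(y_1,\dots,y_k)$ on the unit torus put $Y_j=y_j+y_j^{-1}$ and
\begin{gather*}
  \Delta(y)=\prod_{j}(y_j^{\pm2})_\infty\prod_{i<j}(y_i^\pm y_j^\pm)_\infty,\qquad
  \Theta_a(y)=\prod_j(ay_j^\pm)_\infty,\\
  \langle f\rangle=\frac{(q)_\infty^k}{2^kk!}\int f(y)\Delta(y)\,dy,
\end{gather*}
where $dy$ is the normalized Haar measure.
Gustafson's integral of type $C_k$ \cite{Gustafson} is
\begin{align}\label{eq:Gustafson}
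  \left\langle\frac{1}{\Theta_{t_1}\cdots\Theta_{t_{2k+2}}}\right\rangle
  =\frac{(t_1\cdots t_{2k+2})_\infty}{\prod_{l<m}(t_lt_m)_\infty},\qquad |t_l|<1.
\end{align}

Let $Q_\lambda(x)=P_\lambda(x;q,0)/b_\lambda$, $\lambda\in\Pk$, be
the Macdonald polynomials at $t=0$ in $x=(x_1,\dots,x_k)$ \cite[Chapter VI]{Macdonald}.
They form a basis of the symmetric polynomials.
They satisfy $P_{\lambda+(1^k)}=x_1\cdots x_kP_\lambda$ and
\begin{gather}
  \label{eq:Cauchy}
  \sum_{\lambda}b_\lambda Q_\lambda(x)Q_\lambda(x')=\prod_{i,j}\frac{1}{(x_ix'_j)_\infty},\\
  \label{eq:Pieri}
  Q_\nu(x)\prod_i(ax_i)_\infty=\sum_{\lambda\supset\nu}T_{\lambda\nu}(a)Q_\lambda(x),
\end{gather}
where
\begin{align}\label{eq:T}
  T_{\lambda\nu}(a)=(-a)^{|\lambda|-|\nu|}\prod_{j=1}^k
  q^{\binom{\lambda_j-\nu_j}{2}}\qbin{\lambda_j-\nu_{j+1}}{\nu_j-\nu_{j+1}},
  \qquad \qbin{A}{i}=\frac{(q)_A}{(q)_i(q)_{A-i}}.
\end{align}
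Formula \eqref{eq:Pieri} is the image, under Macdonald's duality \cite[VI (5.1)]{Macdonald}, of
the known expansion of a Hall--Littlewood polynomial multiplied by $\prod_i(1-x_i)^{-1}$ \cite{Kirillov,Lascoux}.

Fix $w\in(-1,1)$.
We define $H^a_\lambda(y)$ for $\lambda\in\Pk$ by
\begin{align}\label{eq:H}
  \sum_{\lambda}H^a_\lambda(y)Q_\lambda(x)
  =\prod_{i<j}(x_ix_j)_\infty\prod_{i}\frac{(ax_i)_\infty(wx_i)_\infty}{\Theta_{x_i}(y)}.
\end{align}
The generating function is modelled on the Cauchy identities for Koornwinder polynomials \cite{Rains},
but no property of those polynomials is needed.
Clearly $H^a_\emptyset=1$, and \eqref{eq:Pieri} gives
\begin{align}\label{eq:connection}
  H^a_\lambda=\sum_{\nu\subset\lambda}T_{\lambda\nu}(a)H^0_\nu.
\end{align}

\begin{prop}\label{prop:orthogonality}
  Let $a\in(-1,1)$.
  The $H^a_\lambda$ form a basis of the symmetric polynomials in $Y_1,\dots,Y_k$, and
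  \begin{align}\label{eq:orthogonality}
    \left\langle\frac{H^a_\lambda H^a_\mu}{\Theta_a\Theta_w}\right\rangle
    =\delta_{\lambda\mu}\frac{b_\lambda}{(awq^{\lambda_k})_\infty}.
  \end{align}
\end{prop}

\begin{proof}
  Multiply two copies of \eqref{eq:H}, in the variables $x$ and $x'$, and apply
  \eqref{eq:Gustafson} with the $2k+2$ parameters $x,x',a,w$.
  With $X=\prod_ix_ix'_i$ we get
  \begin{align*}
    \sum_{\lambda,\mu}\left\langle\frac{H^a_\lambda H^a_\mu}{\Theta_a\Theta_w}\right\rangle Q_\lambda(x)Q_\mu(x')
    =\frac{(awX)_\infty}{(aw)_\infty\prod_{i,j}(x_ix'_j)_\infty}.
  \end{align*}
  If $\lambda_k=0$ then replacing $\lambda$ by $\lambda+(m^k)$ multiplies the summand of \eqref{eq:Cauchy} by $X^m/(q)_m$.
  Since $\sum_m(c)_mX^m/(q)_m=(cX)_\infty/(X)_\infty$, inserting the factor $(aw)_{\lambda_k}$ in \eqref{eq:Cauchy}
  multiplies the sum by $(awX)_\infty$.
  This proves \eqref{eq:orthogonality}.

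  By \eqref{eq:H}, $H^a_\lambda$ is a symmetric polynomial in $Y$ of degree at most $|\lambda|$.
  The $H^a_\lambda$ with $|\lambda|\le m$ are independent by \eqref{eq:orthogonality},
  and their number is the dimension of the space of symmetric polynomials of degree at most $m$.
\end{proof}

The relation with the Toda molecule is easiest to see for $k=1$ and $w=0$.
Then
\begin{align*}
  H^a_m=H^{aq}_m-a(1-q^m)H^{aq}_{m-1},\qquad
  (1-ay)(1-a/y)H^{aq}_m=H^a_m-aH^a_{m+1}.
\end{align*}
This is a Lax pair for the discrete Toda molecule with shifts, the time step being $a\to aq$.
The matrix $T(a)$ is the product of the lower bidiagonal factors over all times, so it is a matrix of weighted lattice paths.
For general $k$ we work with $T(a)$ directly.

We need the polynomials indexed by single columns in explicit form.

\begin{prop}\label{prop:columns}
  Let $w=0$ and $0\le d\le k$.
  Then $H^a_{(1^d)}$ is the coefficient of $\beta^d$ in
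  $\frac{1-\beta^2}{1+a\beta}\prod_j(1+\beta y_j)(1+\beta/y_j)$.
\end{prop}

\begin{proof}
  In terms of the power sums $p_m$ the right-hand side of \eqref{eq:H} is
  \begin{align*}
    \exp\sum_{m\ge1}\frac{1}{m(1-q^m)}
    \Big(p_m\Big(\sum_j(y_j^m+y_j^{-m})-a^m\Big)-\frac{p_m^2-p_{2m}}{2}\Big).
  \end{align*}
  Regard this as a symmetric function in infinitely many variables and expand it in the $Q_\lambda$.
  The coefficients with $\lambda\in\Pk$ are still $H^a_\lambda$.
  By \cite[VI (5.1)]{Macdonald} the homomorphism $p_m\mapsto(-1)^{m-1}(1-q^m)\beta^m$ sends
  $Q_{(1^d)}$ to $\beta^d$ and all the other $Q_\lambda$ to $0$.
  It sends the exponential to the stated product.
\end{proof}

\section{Zigzag combinatorics}
\label{sec:zigzags}

A {\em zigzag} of length $r$ ending at $\mu$ is a sequence in $\Pk$ of the form
\begin{align*}
  \emptyset=\nu^0\subset\lambda^1\supset\nu^1\subset\lambda^2\supset\dots\subset\lambda^r\supset\nu^r\subset\mu.
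\end{align*}
We call the $\lambda^i$ its {\em peaks} and $\nu^1,\dots,\nu^r$ its {\em valleys}.
Each partition is thought of as a diagonal of $k$ cells attached to a corner.
Given parameters $a_1,\dots,a_{r+1}$ we define the weight of the zigzag to be
\begin{align}\label{eq:weight}
  T_{\mu\nu^r}(a_{r+1})\prod_{i=1}^r
  T_{\lambda^i\nu^{i-1}}(a_i)\,\frac{(a_iwq^{\lambda^i_k})_\infty}{b_{\lambda^i}}\,T_{\lambda^i\nu^i}(a_i)\,b_{\nu^i}.
\end{align}
Let $Z_r(\mu)$ denote the sum of the weights of all these zigzags.
If $0<a_i<1$ for all $i$ then every weight has the sign $(-1)^{|\mu|}$, so the order of summation is immaterial.

\begin{thm}\label{thm:zigzag}
  Let $a_1,\dots,a_{r+1}\in(0,1)$.
  Then
  \begin{align*}
    Z_r(\mu)=\left\langle\frac{\Theta_{a_1}\cdots\Theta_{a_r}H^{a_{r+1}}_\mu}{\Theta_w}\right\rangle.
  \end{align*}
  In particular $Z_r(\mu)$ is symmetric in $a_1,\dots,a_r$.
\end{thm}

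The proof rests on the next lemma, which says that a peak acts as multiplication by $\Theta_a$.

\begin{lem}\label{lem:peak}
  Let $a\in(0,1)$, and let $f$ and $g$ be real continuous symmetric functions of $Y\in[-2,2]^k$.
  Then
  \begin{align*}
    \left\langle\frac{\Theta_afg}{\Theta_w}\right\rangle
    =\sum_{\lambda\in\Pk}\left\langle\frac{fH^a_\lambda}{\Theta_w}\right\rangle
    \frac{(awq^{\lambda_k})_\infty}{b_\lambda}
    \left\langle\frac{H^a_\lambda g}{\Theta_w}\right\rangle.
  \end{align*}
\end{lem}

\begin{proof}
  The weight $\Delta/(\Theta_a\Theta_w)$ is nonnegative on the torus.
  By Proposition \ref{prop:orthogonality} and the Stone--Weierstrass theorem
  the $H^a_\lambda$ are a complete orthogonal system of symmetric functions for this weight.
  The claim is Parseval's identity for $\Theta_af$ and $\Theta_ag$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zigzag}]
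  From \eqref{eq:connection} and the case $a=0$ of \eqref{eq:orthogonality} we have
  \begin{align}\label{eq:valleySum}
    \left\langle\frac{H^a_\lambda H^{a'}_\mu}{\Theta_w}\right\rangle
    =\sum_\nu T_{\lambda\nu}(a)\,b_\nu\,T_{\mu\nu}(a').
  \end{align}
  With $\lambda=\emptyset$ this is the theorem for $r=0$.
  For $r\ge1$ apply Lemma \ref{lem:peak} with
  $a=a_r$, $f=\Theta_{a_1}\cdots\Theta_{a_{r-1}}$ and $g=H^{a_{r+1}}_\mu$.
  The first bracket in the sum is $Z_{r-1}(\lambda)$ by induction, and the second is given by \eqref{eq:valleySum}.
  The result is the decomposition of $Z_r(\mu)$ according to the last peak and the last valley.
\end{proof}

When the parameters alternate suitably the valleys can be deleted, and the series of the Introduction appears.

\begin{thm}\label{thm:constantTerm}
  Let $q<a<1$ and $z=a^2/q$.
  Put $a_i=a$ for odd $i$ and $a_i=q/a$ for even $i$.
  For $r\ge1$ and $\mu\in\Pk$ then
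  \begin{multline}\label{eq:constantTerm}
    \sum_{\blam\in\Pk^r}q^{E(\blam)-(\lambda^r,\mu)}
    \prod_{i=1}^r z^{(-1)^{i-1}|\lambda^i|}\frac{(a_iwq^{\lambda^i_k})_\infty}{b_{\lambda^i}}\\
    =\frac{1}{T_{\mu\emptyset}(a_{r+1})}
    \left\langle\frac{\Theta_{a_1}\cdots\Theta_{a_r}H^{a_{r+1}}_\mu}{\Theta_w}\right\rangle.
  \end{multline}
  The formula also holds for $a=q$.
\end{thm}

The deletion is carried out by the following lemma.
In generating function form it is equivalent to Warnaar's $A_2$ Cauchy identity \cite{Warnaar}.

\begin{lem}\label{lem:valley}
  If $aa'=q$ then
  \begin{align}\label{eq:valley}
    \sum_\nu T_{\lambda\nu}(a)\,b_\nu\,T_{\mu\nu}(a')
    =q^{-(\lambda,\mu)}\,T_{\lambda\emptyset}(a)\,T_{\mu\emptyset}(a').
  \end{align}
\end{lem}

\begin{proof}
  By \eqref{eq:T} the summand is $(-a)^{|\lambda|}(-a')^{|\mu|}\prod_{j=1}^kc_j$ where
  \begin{align*}
    c_j=q^{\binom{\lambda_j-\nu_j}{2}+\binom{\mu_j-\nu_j}{2}-\nu_j}
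    \qbin{\lambda_j-\nu_{j+1}}{\nu_j-\nu_{j+1}}\qbin{\mu_j-\nu_{j+1}}{\nu_j-\nu_{j+1}}(q)_{\nu_j-\nu_{j+1}}.
  \end{align*}
  Fix $\nu_{j+1}$ and put $A=\lambda_j-\nu_{j+1}$, $B=\mu_j-\nu_{j+1}$ and $i=\nu_j-\nu_{j+1}$.
  The $q$-Chu--Vandermonde sum \cite[(II.6)]{GR} gives
  \begin{align*}
    \sum_{\nu_j=\nu_{j+1}}^{\min(\lambda_j,\mu_j)}c_j
    &=q^{\binom A2+\binom B2-\nu_{j+1}}\sum_{i\ge0}\frac{(q^{-A})_i(q^{-B})_i}{(q)_i}q^i\\
    &=q^{\binom A2+\binom B2-\nu_{j+1}-AB}
    =q^{\binom{\lambda_j}{2}+\binom{\mu_j}{2}-\lambda_j\mu_j}.
  \end{align*}
  The result does not depend on $\nu_{j+1}$.
  We can therefore remove the cells $\nu_1,\nu_2,\dots,\nu_k$ of the diagonal one after another.
  Since $T_{\lambda\emptyset}(a)=(-a)^{|\lambda|}q^{\sum_j\binom{\lambda_j}{2}}$ we obtain \eqref{eq:valley}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constantTerm}]
  We have $a_ia_{i+1}=q$ for every $i$, so Lemma \ref{lem:valley} applies to all the valleys in \eqref{eq:weight}.
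  What remains is $T_{\mu\emptyset}(a_{r+1})$, the factors $q^{-(\lambda^i,\lambda^{i+1})}$ with $\lambda^{r+1}=\mu$,
  and for each peak the factor $(a_iwq^{\lambda^i_k})_\infty/b_{\lambda^i}$ times
  \begin{align*}
    T_{\lambda^i\emptyset}(a_i)^2=q^{(\lambda^i,\lambda^i)}(a_i^2/q)^{|\lambda^i|}
    =q^{(\lambda^i,\lambda^i)}z^{(-1)^{i-1}|\lambda^i|}.
  \end{align*}
  Theorem \ref{thm:zigzag} now gives \eqref{eq:constantTerm}.
  Both sides are continuous in $a>0$, the left-hand side because $E$ is positive definite.
  Hence the formula extends to $a=q$.
\end{proof}

\section{Rogers--Ramanujan identities for $A_r$}
\label{sec:identities}

Let $r\ge1$ and write $N=r+1=2n+\varepsilon$ with $\varepsilon\in\{0,1\}$.
Put $\sigma=(-1)^{\varepsilon+1}$.
For $u,v\in\mathbb{R}^n$ and $\delta\in\{0,1\}$ define
\begin{gather*}
  \xi(v)=\prod_iv_i^\varepsilon\prod_{i<j}(v_j^2-v_i^2),\qquad
  \rho^{(\delta)}_i=i-1+\frac{\varepsilon+\delta}{2},\\
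  S(u;h)=\frac{1}{(q)_\infty^{N(N-1)/2}}\sum_{m\in\mathbb{Z}^n}\sigma^{m_1+\dots+m_n}\,\xi(u+hm)\,
  q^{\frac{\|u+hm\|^2-\|u\|^2}{2h}}.
\end{gather*}
We can now state the main result.

\begin{thm}\label{thm:main}
  {\rm(a)} For $\delta\in\{0,1\}$,
  \begin{align*}
    \sum_{\blam\in\Pk^r}\frac{q^{E(\blam)}}{\prod_{i=1}^rb_{\lambda^i}(-q)_{\lambda^i_k}^{1-\delta}}
    =\frac{S(\rho^{(\delta)};N+2k+\delta)}{\xi(\rho^{(\delta)})}.
  \end{align*}
  {\rm(b)} Let $0\le d\le k$ if $N$ is even, and let $d=0$ if $N$ is odd.
  With $u=\rho^{(1)}+(k-d,k,\dots,k)$,
  \begin{align*}
    \sum_{\blam\in\Pk^r}
    \frac{q^{E(\blam)+\sum_i(-1)^{i-1}|\lambda^i|-(\lambda^r_1+\dots+\lambda^r_d)}}{\prod_{i=1}^rb_{\lambda^i}}
    =\frac{S(u;N+2k+1)}{\xi(\rho^{(1)})}.
  \end{align*}
\end{thm}

For even $N$, part (a) with $\delta=1$ is \eqref{eq:WZ} for $\tau=0$, and part (b) with $d=0$ is \eqref{eq:WZ} for $\tau=1$.
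For odd $N$, part (a) with $\delta=1$ recovers the theorem of Feigin and Stoyanovsky.

It remains to evaluate the constant term in \eqref{eq:constantTerm}, and two lemmas serve this purpose.
Let $\theta(y)=(y)_\infty(q/y)_\infty$, so that $\theta(qy)=-y^{-1}\theta(y)$, and put
\begin{gather*}
  \varphi_1(y)=(y^{1/2}-y^{-1/2})(qy^\pm)_\infty,\qquad
  \varphi_2(y)=(y^{1/2}+y^{-1/2})(-qy^\pm)_\infty,\\
  \varphi_3(y)=(q^{1/2}y^\pm)_\infty,\qquad
  \varphi_4(y)=(-q^{1/2}y^\pm)_\infty,\\
  D(x,y)=x^{-1}\theta(xy)\theta(x/y)=(x+x^{-1}-y-y^{-1})(qx^\pm y^\pm)_\infty.
\end{gather*}
A {\em type} is a triple $(e_1,e_3,e_4)\in\{0,1\}^3$ such that $e_1=1$ or $e_3=e_4=1$.
Given a type we set
\begin{gather*}
  \psi=\varphi_1^{e_1}\varphi_2\varphi_3^{e_3}\varphi_4^{e_4},\qquad
  \Omega=\Theta_1^{1-e_1}\Theta_{q^{1/2}}^{1-e_3}\Theta_{-q^{1/2}}^{1-e_4},\\
  \eta=(-1)^{e_1},\qquad \omega_j=j-\frac{1-e_1}{2}.
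\end{gather*}
For any number of variables $y_1,y_2,\dots$ let
\begin{align*}
  W(y)&=\prod_j\psi(y_j)\prod_{i<j}D(y_j,y_i),\\
  V(y)&=\det\big(y_i^{\omega_j}+\eta y_i^{-\omega_j}\big)
  =\prod_j\big(y_j^{\omega_1}+\eta y_j^{-\omega_1}\big)\prod_{i<j}(Y_j-Y_i).
\end{align*}
The elementary factorizations
\begin{gather*}
  (y^{\pm2})_\infty=-(y-y^{-1})\varphi_1\varphi_2\varphi_3\varphi_4,\qquad
  (y^\pm)_\infty=-(y^{1/2}-y^{-1/2})\varphi_1,\\
  (y_i^\pm y_j^\pm)_\infty=(Y_j-Y_i)D(y_j,y_i)
\end{gather*}
show that in $M$ variables
\begin{align}\label{eq:DeltaVW}
  \Delta/\Omega=\eta^MVW.
\end{align}
Finally fix $M\ge1$, put $h=2M-1+e_1+e_3+e_4$, and define for $1\le j\le M$
\begin{align*}
  f_j(y)=\sum_{m\in\mathbb{Z}}(-1)^{(e_1+e_3)m}q^{\frac{(\omega_j+hm)^2-\omega_j^2}{2h}}
  \big(y^{\omega_j+hm}+\eta y^{-\omega_j-hm}\big).
\end{align*}

The first lemma is a set of Macdonald identities in the determinant form of Rosengren and Schlosser \cite{RS}.
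We include a short proof along their lines to fix the normalization.

\begin{lem}\label{lem:Macdonald}
  We have $\det_{1\le i,j\le M}(f_j(y_i))=\gamma\,(q)_\infty^MW(y)$,
  where $\gamma=2(-q)_\infty$ if $e_3=e_4=0$ and $\gamma=1$ otherwise.
\end{lem}

\begin{proof}
  Each $f=f_j$ satisfies
  \begin{align*}
    f(1/y)=\eta f(y),\qquad f(qy)=(-1)^{e_1+e_3}q^{-h/2}y^{-h}f(y),
  \end{align*}
  and so does $W$ in each variable.
  The series shows that $f(-1)=0$, and that $f(1)=0$ if $e_1=1$.
  Comparing $f(qy)$ with $f(1/y)$ at $y=q^{-1/2}$ and at $y=-q^{-1/2}$ shows that $f$ vanishes at
  the former point if $e_3=1$ and at the latter if $e_4=1$.
  The determinant also vanishes when $y_i\in y_j^{\pm1}q^{\mathbb{Z}}$ with $i\ne j$.
  Its quotient by $W$ is thus holomorphic in each $y_i\in\mathbb{C}^\times$ and invariant under $y_i\to qy_i$.
  Hence the quotient is a constant $c$.

  We have $0<\omega_i+\omega_j\le h$, with equality only if $i=j=M$ and $e_3=e_4=0$.
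  Therefore
  \begin{align}\label{eq:biorthogonal}
    \int\eta\,(y^{\omega_i}+\eta y^{-\omega_i})f_j(y)\,dy=2\delta_{ij},
  \end{align}
  apart from that exceptional case, in which the value is $4$.
  Multiply $\det(f_j(y_i))=cW$ by $\eta^MV$ and integrate.
  By \eqref{eq:DeltaVW} and \eqref{eq:biorthogonal}, $c\langle1/\Omega\rangle$ equals
  $2(q)_\infty^M$ if $e_3=e_4=0$ and $(q)_\infty^M$ otherwise, the bracket being taken in $M$ variables.
  By \eqref{eq:Gustafson}, $\langle1/\Omega\rangle$ equals $1/(-q)_\infty$ and $1$ respectively.
  (For $\Omega=\Theta_1$ let $t_1\uparrow1$.
  Dominated convergence applies because $|1-y|\le2|1-t_1y|$ on the unit circle.)
\end{proof}

For $0\le d\le k$ let $V_d(y_1,\dots,y_k)$ be the determinant defined like $V$, but with
the exponents $\omega_1,\dots,\omega_{k+1}$ from which $\omega_{k+1-d}$ is omitted.
Thus $V_0=V$.

\begin{lem}\label{lem:Laplace}
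  Let $M=k+n$ with $n\ge1$, and assume that $d=0$ unless $e_1=0$.
  With the bracket taken in $y_1,\dots,y_k$,
  \begin{align}\label{eq:Laplace}
    \left\langle\frac{V_d}{V\Omega}\prod_{i=1}^n\prod_{j=1}^kD(x_i,y_j)\right\rangle
    =\frac{(-1)^d\det(f_l(x_i))}{\gamma\,(q)_\infty^nW(x_1,\dots,x_n)},
  \end{align}
  where $1\le i\le n$ and $l$ runs through $k+1-d,k+2,\dots,k+n$.
  Moreover if $e_1=0$ and $w=0$ then $V_d/V=H^1_{(1^d)}$.
\end{lem}

\begin{proof}
  We have $W(y,x)=W(y)W(x)\prod_{i,j}D(x_i,y_j)$.
  By \eqref{eq:DeltaVW} the left-hand side of \eqref{eq:Laplace} is therefore
  \begin{align*}
    \frac{(q)_\infty^k}{2^kk!\,W(x)}\int\eta^kV_d(y)\,W(y,x)\,dy.
  \end{align*}
  Replace $W(y,x)$ by the determinant of Lemma \ref{lem:Macdonald} and take the Laplace expansion along the rows of $y_1,\dots,y_k$.
  By \eqref{eq:biorthogonal} only the minor with the columns $\{1,\dots,k+1\}\setminus\{k+1-d\}$ survives the integration,
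  and the exceptional case does not occur.
  This minor contributes $2^kk!$ and comes with the sign $(-1)^d$.
  This proves \eqref{eq:Laplace}.

  Let $e_1=0$.
  Expanding $V(y_1,\dots,y_k,x)$ along the last row gives
  \begin{align*}
    \sum_{d=0}^k(-1)^d\frac{V_d}{V}\big(x^{k-d+1/2}+x^{-k+d-1/2}\big)
    =x^{-k-1/2}(1+x)\prod_j(1-xy_j)(1-x/y_j).
  \end{align*}
  Compare the coefficients of $x^{-k+d-1/2}$ and use Proposition \ref{prop:columns} with $a=1$ and $\beta=-x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  In both parts we let all the $x_i$ in \eqref{eq:Laplace} tend to one point.
  We use the limit
  \begin{align}\label{eq:confluent}
    \lim_{s\to0}\frac{\det\big(e^{v_js_i}+(-1)^\varepsilon e^{-v_js_i}\big)}{\xi(s)}
    =\frac{2^n\xi(v)}{\prod_{j=1}^n(2j-2+\varepsilon)!}=\frac{2^n\xi(v)}{\xi(\rho^{(1)})},
  \end{align}
  which follows from the Taylor expansion of the entries.
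  It may be applied term by term because the theta series converge locally uniformly.
  Note also that $n+2n\varepsilon+2n(n-1)=N(N-1)/2$.

  Part (b):
  Take $a=q$, $w=0$ and $\mu=(1^d)$ in Theorem \ref{thm:constantTerm}.
  Then $z=q$, and the left-hand side of \eqref{eq:constantTerm} is the series in (b).
  If $d>0$ then $r$ is odd and $a_{r+1}=1$, so in every case $T_{\mu\emptyset}(a_{r+1})=(-1)^d$.
  Choose the type $(\varepsilon,1,1)$ and $M=k+n$.
  Then $h=N+2k+1$, $\gamma=1$, $(-1)^{e_1+e_3}=\sigma$ and
  \begin{align*}
    \Theta_{a_1}\cdots\Theta_{a_r}=\frac{(\Theta_q\Theta_1)^n}{\Omega}=\frac{1}{\Omega}\prod_jD(1,y_j)^n.
  \end{align*}
  By Lemma \ref{lem:Laplace} the series is the limit of $\det(f_l(x_i))/((q)_\infty^nW(x))$ as $x_i=e^{s_i}\to1$.
  The exponents $\omega_l$ of the $n$ columns are the components of $u$.
  Since $\varphi_2\varphi_3\varphi_4=2$ at $y=1$, we have
  \begin{gather*}
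    \psi(e^s)\sim2s^\varepsilon(q)_\infty^{2\varepsilon},\qquad
    D(e^{s_j},e^{s_i})\sim(s_j^2-s_i^2)(q)_\infty^4.
  \end{gather*}
  Hence $(q)_\infty^nW(x)\sim2^n\xi(s)(q)_\infty^{N(N-1)/2}$.
  Expanding the determinant by multilinearity and applying \eqref{eq:confluent} we obtain (b).

  Part (a):
  Take $a=q^{1/2}$ and $\mu=\emptyset$ in Theorem \ref{thm:constantTerm}, with
  $w=0$ if $\delta=1$ and $w=-q^{1/2}$ if $\delta=0$.
  Let $F$ be the series in (a).
  The left-hand side of \eqref{eq:constantTerm} is $(-q)_\infty^{r(1-\delta)}F$.
  Choose the type $(1,\varepsilon,\delta)$ and $M=k+n$.
  Then $h=N+2k+\delta$ and again $(-1)^{e_1+e_3}=\sigma$.
  We write $\approx$ for equality up to a factor $cq^e$ with $c\ne0$ and $e$ independent of $q$.
  Since
  \begin{align*}
    \frac{\Theta_{q^{1/2}}^r}{\Theta_w}=\frac{\Theta_{q^{1/2}}^{2n}}{\Omega}
    \approx\frac1\Omega\prod_jD(q^{1/2},y_j)^n,
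  \end{align*}
  we need the limit of \eqref{eq:Laplace} with $d=0$ as $x_i=q^{1/2}e^{s_i}\to q^{1/2}$.

  Put $\omega'_l=h/2-\omega_l$.
  For $l=k+1,\dots,k+n$ these numbers are the components of $\rho^{(\delta)}$ in reverse order.
  Shifting $m$ by one in the first half of the series for $f_l$, and then replacing $m$ by $-m$, we find
  \begin{align*}
    f_l(q^{1/2}e^s)=-q^{-\omega_l/2}e^{-hs/2}\sum_{m\in\mathbb{Z}}\sigma^m
    q^{\frac{v^2-\omega_l'^2}{2h}}\big(e^{vs}+(-1)^\varepsilon e^{-vs}\big),
    \qquad v=\omega'_l+hm.
  \end{align*}
  At $y=q^{1/2}$ we have $\varphi_1\varphi_2\approx(-q)_\infty^{-2}$ and $\varphi_4=2(-q)_\infty^2$.
  Moreover
  \begin{align*}
    \varphi_3(q^{1/2}e^s)\sim s\,(q)_\infty^2,\qquad
    D(x_j,x_i)\sim-q^{-1/2}(s_j^2-s_i^2)(q)_\infty^4.
  \end{align*}
  Hence
  \begin{align*}
    \lim_{s\to0}\frac{(q)_\infty^nW(x)}{\xi(s)}\approx(q)_\infty^{N(N-1)/2}(-q)_\infty^{-2n(1-\delta)},
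  \end{align*}
  and \eqref{eq:confluent} gives
  \begin{align*}
    (-q)_\infty^{r(1-\delta)}F\approx\gamma^{-1}(-q)_\infty^{2n(1-\delta)}S(\rho^{(\delta)};h).
  \end{align*}
  The powers of $(-q)_\infty$ cancel, because $r=2n-1+\varepsilon$ and
  $\gamma$ contains one such factor exactly when $\varepsilon=\delta=0$.
  Thus $F\approx S(\rho^{(\delta)};h)/\xi(\rho^{(\delta)})$.
  Both sides tend to $1$ as $q\to0$, the left because $E$ is positive definite and
  the right because $0\le2\rho^{(\delta)}_i<h$.
  They are therefore equal.
\end{proof}

\section{An example}
\label{sec:example}

For $r=1$, Theorem \ref{thm:main}(b) is exactly \eqref{eq:AG}.
The first case of \eqref{eq:WZ} which is covered neither by \eqref{eq:AG} nor by the theorem of Warnaar and Zudilin is
$r=3$ and $k=2$, with modulus $9$.
For $\tau=0$ it reads
\begin{multline*}
  \sum_{\lambda,\mu,\nu\in\mathcal{P}_2}
  \frac{q^{(\lambda,\lambda)+(\mu,\mu)+(\nu,\nu)-(\lambda,\mu)-(\mu,\nu)}}{b_\lambda b_\mu b_\nu}\\
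  =\frac{1}{(q)_\infty^6}\sum_{i,j\in\mathbb{Z}}(-1)^{i+j}
  \frac{(9j-9i+1)(9j+9i+2)}{2}\,q^{(9i^2+i+9j^2+3j)/2},
\end{multline*}
and both sides begin with $1+6q+27q^2+70q^3$.
Theorem \ref{thm:main}(b) adds three identities with the same modulus, for
$u=(\frac52,\frac72)$, $(\frac32,\frac72)$ and $(\frac12,\frac72)$.
Their constant terms are $3$, $5$ and $6$.

More generally let $r=2n-1$ and $d=0$.
The constant term of the identity in Theorem \ref{thm:main}(b) is then
\begin{align*}
  \frac{\xi(u)}{\xi(\rho^{(1)})}=\prod_{1\le i<j\le n}\frac{2k+i+j-1}{i+j-1}.
\end{align*}
This is Proctor's formula \cite{Proctor} for the number of reverse plane partitions of
staircase shape $(n-1,\dots,2,1)$ with parts at most $k$.

\end{document}
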